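# Semistable reduction for K3 surfaces in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every K3 surface over a complete discretely valued field with perfect residue field acquires a Kulikov model after a finite extension. There is no condition on the characteristic or on the degree of a polarization. It follows that the Néron–Ogg–Shafarevich criterion holds for all such K3 surfaces, and that K3 surfaces with complex multiplication have potentially good reduction everywhere.

## 1. Introduction

Let $O$ be an excellent henselian discrete valuation ring, for example a complete one, with perfect residue field of characteristic $p>0$. Its fraction field $K$ may have characteristic $0$ or $p$.

A *model* of a K3 surface $X/K$ is a proper flat algebraic space over $O$ with generic fibre $X$. It is a *Kulikov model* if it is regular, its geometric special fibre is a reduced normal crossings divisor with smooth components, and its relative canonical sheaf is trivial. We say that $X$ has *good reduction* if it has a smooth model.

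**Theorem A.** *Every K3 surface over $K$ has a Kulikov model after a finite extension of $K$.*

**Theorem B.** *Let $\ell\ne p$. A K3 surface $X/K$ has good reduction after a finite extension if and only if inertia acts on $H^2(X_{\bar K},\mathbf Q_\ell)$ through a finite quotient.*

Theorem A is Assumption $(\star)$ of Liedtke and Matsumoto [LM]. Every result proved under that assumption therefore becomes unconditional.

**Corollary C.**

1. *If $\operatorname{char}K=0$ and $H^2(X_{\bar K},\mathbf Q_\ell)$ is unramified, then $X$ has good reduction over a finite unramified extension. The criteria of [CLL] hold without $(\star)$.*
2. *A K3 surface with complex multiplication over a number field has potentially good reduction at every finite place.*
3. *Taelman's Honda–Tate theorem for K3 surfaces, up to extension of the finite field [T2], and his classification of ordinary K3 surfaces [T3], hold without $(\star)$.*

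Parts 1 and 3 combine Theorem A with [LM, Theorem 1.3] and the papers cited. For part 2, the reciprocity law in [T1] shows that the Galois representation is potentially abelian. Inertia then acts through a finite quotient by local class field theory, and Theorem B applies.

### Previous results

In residue characteristic zero, Kulikov models exist by Kulikov and Persson–Pinkham [Ku, PP]. In mixed characteristic, the best general result I know is due to Maulik and Matsumoto [Mau, Mat]. It requires an ample line bundle $L$ with $p>L^2+4$; see [LM, Theorem 1.2].

For Theorem B, Bragg and Yang [BY] treated mixed characteristic when $p$ is odd and $X$ has a line bundle of degree prime to $p$. They proved the supersingular case, and the ordinary case for $p\ge5$. They reduced the other cases to the Hecke orbit conjecture, which D'Addezio and van Hoften [DvH] later proved under a mild hypothesis on $p$. Ito [It] obtained the Honda–Tate statement for large $p$.

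Theorem B removes all restrictions on $p$ and on the degree. Theorem A also treats infinite monodromy, which the Hecke orbit method does not address.

### Method

We use neither resolution of singularities nor the minimal model program in characteristic $p$. We start from the period map to the Shimura stack of [T1], and construct enough degenerations to cover a compactified integral model.

- Section 3 shows that smooth K3 surfaces cover an open subset of the integral model, for every $p$ and every degree.
- Section 4 shows that this subset is stable under Hecke correspondences. This idea is due to Bragg and Yang, building on Huybrechts [Hu].
- Section 5 shows that it contains all supersingular points. The induction is inspired by the twistor lines of [BL], but is carried out in characteristic zero with integral $p$-adic Hodge theory.
- Sections 6 and 7 cover the boundary by smoothings of Kulikov surfaces. These are integral versions of the complex families of [FS, AE].
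- Section 8 shows that nothing is left uncovered.

## 2. Preliminaries

### 2.1 Conventions

It suffices to treat complete $O$ with countable algebraically closed residue field $k$. Indeed, over the completed maximal unramified extension, $X$ descends to a complete subfield of this kind with the same uniformizer. A model found after completion can be approximated, modulo the square of a uniformizer, by a model of $X$ over a finite extension of the original field (Artin approximation). This preserves being smooth or Kulikov.

Put $W=W(k)$. From now on, $K$ denotes a complete discretely valued field whose ring $O_K$ is a local $W$-algebra with residue field $k$. **We replace $K$ by finite extensions without comment.**

Identify an algebraic closure of $W[1/p]$ with $\mathbf C$. Every complex projective K3 surface is then defined over some $K$. Call it *good* if it has potentially good reduction. Rational Hodge isometries between K3 surfaces are absolute Hodge [De2], so they are Galois equivariant for large $K$.

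We write $Q(x)=x^2/2$. The K3 lattice is $\Lambda$ and the hyperbolic plane is $\mathbb H$.

**Lemma 2.1.** *Let $\operatorname{char}K=0$. Let $\mathcal V/O_K$ be a smooth proper family of surfaces. Let $\mathcal D$ be a relative anticanonical divisor, possibly empty, whose components are smooth over $O_K$. Let $L$ be nef on the generic fibre. After a modification away from $\mathcal D$ which changes neither fibre up to isomorphism, $L$ is nef on both fibres.*

*Proof.* The specialization $L_0$ is pseudo-effective. A curve $C$ with $L_0\cdot C<0$ has $C^2<0$ and does not lift. So it is neither a component of $\mathcal D_0$ nor a $(-1)$-curve. By adjunction it is a $(-2)$-curve disjoint from $\mathcal D$.

Flop it: contract it to a point $xy=(z-a)(z-b)$ and take the other small resolution [LM, §4]. This replaces $L_0$ by $L_0+(L_0\cdot C)C$. The degree of $L_0$ against a fixed ample class drops and stays nonnegative, so the process stops. ∎

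### 2.2 Shimura varieties

Fix a primitive $\lambda\in\Lambda$ with $\lambda^2=2d>0$, and put $V=\lambda^\perp\otimes\mathbf Q$. Choose an integer $m>0$ such that $-m$ is a square in $\mathbf Z_p^\times$. Put
$$V^\sharp=V\perp\mathbf Q\lambda^\sharp,\qquad(\lambda^\sharp)^2=-2dm.$$
Identify $V^\sharp\otimes\mathbf Q_p$ with $\Lambda\otimes\mathbf Q_p$ by $\lambda^\sharp=\sqrt{-m}\,\lambda$. Then $\Lambda^\sharp=V^\sharp\cap(\Lambda\otimes\mathbf Z_p)$ is a self-dual $\mathbf Z_{(p)}$-lattice of signature $(2,20)$. Let $\mathrm{Cl}$ be its Clifford algebra. We suppress the usual change of sign of the form.

Consider the Kuga–Satake embeddings
$$\mathrm{GSpin}(V)\subset\mathrm{GSpin}(V^\sharp)\subset\mathrm{GSp}(\mathrm{Cl}_{\mathbf Q}).$$
At $p$, take as level the stabilizer of $\mathrm{Cl}\otimes\mathbf Z_p$. Away from $p$, take sufficiently small level. We obtain finite maps $\mathrm{Sh}\to\mathrm{Sh}^\sharp\to\mathcal A_{\mathbf Q}$. Here $\mathcal A/\mathbf Z_{(p)}$ is a fine moduli space of principally polarized abelian varieties of dimension $g$ with prime-to-$p$ level.

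Let $S\to S^\sharp\to\mathcal A$ be the normalizations, and let $A$ be the universal abelian scheme. Fix an odd prime $\ell\neq p$ not dividing the level. We use the following fact repeatedly.

> (∗) A monodromy group which acts trivially on $V_\ell$ and on the $\ell$-power roots of unity acts on $T_\ell A$ through $\pm1$.

Let $\mathcal M/\mathbf Z_{(p)}$ be the stack of smooth K3 algebraic spaces with a nef class $L$ of square $2d$. It is a Deligne–Mumford stack, locally of finite type [Mau, MP1]. We allow $L$ to be imprimitive, because a primitive class can become divisible by $p$ on reduction. This does not affect the construction of the stack.

### 2.3 Results used

**(I1) Periods** [T1, §5; MP1]. The primitive locus of $\mathcal M_{\mathbf Q}$ has an étale period map to an orthogonal Shimura stack. It is defined over $\mathbf Q$ and is bijective on isomorphism classes of geometric points.

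The variety $\mathrm{Sh}$ is a finite étale cover of this stack. A *marking* of a K3 surface is a lift of its period to $\mathrm{Sh}$. A marking identifies $H^2(\widehat{\mathbf Z}(1))$ with the local system attached to $\Lambda$. Write $X_x$ for the surface belonging to $x\in\mathrm{Sh}(K)$.

**(I2) Integral models** [Ki, KMP, MP1, IIK]. The scheme $S^\sharp$ is smooth. The Kuga–Satake map to $S^\sharp$ extends, and is quasi-finite, over the locus where $L$ is primitive and $\mathcal M$ is smooth. This includes $p=2$.

**(I3) Crystals** [Ki, KMP, BMS1, IIK]. A lattice $T$ in a crystalline representation has a finite free Breuil–Kisin–Fargues module $M(T)$ over $A_{\inf}$. This construction is compatible with tensor products and duals, and
$$M(T)[1/\mu]=T\otimes A_{\inf}[1/\mu].$$
Put $D(T)=M(T)\otimes W$. If $X$ has a smooth model and $T=H^2(X,\mathbf Z_p(1))$, then $M(T)=H^2_{A_{\inf}}\{1\}$ and $D(T)=H^2_{\rm cris}(X_0)(1)$.

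At a geometric point $s$ of $S^\sharp$ in characteristic $p$, the Dieudonné module of $A_s$ is $(\mathrm{Cl}\otimes W,\beta\sigma)$ with $\beta\in\mathrm{GSpin}$. The associated quadratic crystal $D_s=(\Lambda^\sharp\otimes W,\varphi=\beta\sigma)$ has $(D_s+\varphi D_s)/D_s$ of length one. If $\operatorname{char}K=0$ and $x\in S(O_K)$ reduces to $s$, then $D_s=D(H^2(X_x,\mathbf Z_p(1)))$.

In particular, *$D_s$ determines $A_s[p^\infty]$*. Indeed, an isometry of crystals induces an automorphism of the Clifford algebra matching the two elements $\beta$ up to $W^\times$. Rescaling removes this unit.

**(I4) Special endomorphisms** [AGHM, §4.3; MP1, Theorem 6.4; KMP, Appendix A]. The special endomorphisms form a saturated submodule $N(s)\subset\operatorname{End}(A_s)\otimes\mathbf Z_{(p)}$. It maps to $N_s=D_s^{\varphi=1}$, compatibly with (I3). If $N(s)$ has rank $22$, then $N(s)\otimes\mathbf Z_p=N_s$. The rank is $22$ at every supersingular $\bar{\mathbf F}_p$-point.

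In the completion of $S^\sharp$ at $s$, the locus where $f\in N(s)$ deforms is cut out by one equation. The cotangent space of the special fibre is $\operatorname{gr}^0(D_s/p)$, up to tensoring with a line. The linear term of the equation is the class of $f$.

**(I5) Oort's theorems.** Ekedahl–Oort strata of $\mathcal A_k$ are quasi-affine [Oo2]. In a family with constant Newton polygon, the locus with a given geometric $p$-divisible group is closed [Oo3, Theorem 2.2]. An abelian scheme over a complete smooth curve with trivial $\ell$-adic monodromy is isogenous to a constant one after a finite cover [Oo1, Theorem 2.1].

## 3. The integral period map

Choose an étale cover $U_0\to\mathcal M$ by a disjoint union of affine schemes of finite type. Markings form a finite étale scheme over the primitive locus of $U_{0,\mathbf Q}$. Let $U$ be the normalization of $U_0$ in this scheme. It is normal and flat over $\mathbf Z_{(p)}$, of relative dimension $19$.

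**Proposition 3.1.**

1. *The period map extends to $\rho:U\to S$.*
2. *The map $\rho$ is quasi-finite and open.*
3. *If $x\in S(O_K)$ reduces into $\rho(U)$, then $x$ lifts to $U(O_K)$, through any given preimage of its reduction.*
4. *Geometric points of $U$ with the same image carry isomorphic surfaces.*
5. *If $\operatorname{char}K=0$ and $x\in S(O_K)$, then $X_x$ is good if and only if $x$ reduces into $\rho(U)$.*

*Proof.* (1) Let $\Gamma$ be the normalized closure of the graph in $U\times S$. The local system $V_\ell$ extends over $U$. By (∗) and the Néron–Ogg–Shafarevich criterion for abelian varieties, $\Gamma\to U$ is proper.

Let $u\in U(k)$. Every $k$-point of the fibre $\Gamma_u$ lifts to characteristic zero, by flatness. By (I3), its $p$-divisible group is determined by the crystalline cohomology of the surface at $u$. So the proper scheme $\Gamma_u$ maps finitely into one Ekedahl–Oort stratum, and is finite by (I5). Zariski's main theorem gives $\Gamma=U$.

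(2) Suppose that $\rho$ contracts a curve in $U_k$. The corresponding family of K3 surfaces has trivial $\ell$-adic monodromy, and all its closed fibres have isomorphic quadratic crystals. After a finite cover and shrinking, write $L=nL'$ with $L'$ primitive on every fibre. We obtain a reduced curve $C$ in an étale chart of the stack for the degree of $L'$. It has finite monodromy and pointwise constant crystal.

The stack is smooth at a general point of $C$. Otherwise the Hodge Chern class of $L'$ vanishes along $C$. Its de Rham class is nonzero [De1, 1.4] and horizontal, and would then span $F^2$. The Kodaira–Spencer map of $C$ would vanish, which is impossible in an étale chart.

By (I2), the Kuga–Satake family for $L'$ is therefore nonconstant on a cover of $C$. By (∗), after a further cover it has trivial monodromy and extends over the complete curve. By (I5) its Newton polygon is constant. Its $p$-divisible group is pointwise constant on an open subset by (I3), hence everywhere by (I5). The complete curve thus lies in one Ekedahl–Oort stratum, a contradiction.

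So $\rho$ is quasi-finite. It is open because $S$ is normal and every component of $U$ dominates a component of $S$.

(3) The map on completed local rings is a finite map between domains of the same dimension. It is therefore surjective on spectra.

(4) In characteristic zero this is (I1). In characteristic $p$, work over the Witt vectors of the field in question, and lift the common image to characteristic zero. By the argument of (3), the two surfaces are smooth specializations of the same surface. They are not ruled, so they are birational by Matsusaka–Mumford. Birational K3 surfaces are isomorphic.

(5) One direction is (3). Conversely, Lemma 2.1 turns a smooth model into an $O_K$-point of $\mathcal M$. It lifts to $U_0$, and then to $U$ with the marking $x$. ∎

## 4. Neighbours of good surfaces

Let $q$ be a prime, possibly $p$. Let $b\in H^2(X,\mathbf Z)/q$ be nonzero with $Q(b)=0$. Choose a lift with $Q(b)\equiv0\pmod{q^2}$. The *neighbour*
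$$\{x\in H^2(X,\mathbf Z):x\cdot b\equiv0\bmod q\}+\mathbf Z\,b/q$$
is the unique other even unimodular lattice containing the first summand. With its induced Hodge structure, it is $H^2$ of a unique projective K3 surface $X^b$.

**Proposition 4.1.** *Let $\mathcal X$ be a smooth model of $X$. Suppose that $b$ extends to a class in $H^2_{\rm fl}(\mathcal X,\mu_q)$ with nonzero restriction to $X_0$. Then $X^b$ is good.*

*Proof.* On the corresponding $\mu_q$-gerbe, consider torsion-free twisted sheaves $F$ of rank $q$ with trivial determinant and $\chi(F,F)=0$. Over $\mathbf C$ their Mukai vector is, up to the sign of $b$,
$$v=(q,b,Q(b)/q)=q\,e^{b/q}.$$
For a general polarization, their moduli space is a K3 surface with $H^2=v^\perp/\mathbf Zv$ [Yo, §3]. The map $(r,x,s)\mapsto x-rb/q$ identifies this lattice with the neighbour. So the moduli space is $X^b$. We construct a smooth proper model of it.

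*Polarizations.* For a general ample class $H_0$ on $X_0$, every slope-semistable $F$ is stable. If the Brauer class on $X_0$ is nonzero, this holds because there are no twisted sheaves of smaller positive rank.

If the Brauer class is zero, $F$ untwists to a sheaf whose first Chern class is not divisible by $q$. A subsheaf $F'$ of smaller rank and the same slope gives a nonzero class $q\,c_1(F')-\operatorname{rk}(F')c_1(F)$ orthogonal to $H_0$. These classes define a locally finite set of walls [HL, §4.C]. The Bogomolov inequality needed here follows in every characteristic from $\chi(G,G)\le2$ for stable $G$.

The class $H_0$ need not lift. Let $H$ be its orthogonal projection to $\mathrm{NS}(X)_{\mathbf Q}$. Then $H^2\geq H_0^2>0$, and $H$ is positive on curves, so $H$ is ample. We may take $H$ general as well. By construction, $H$-slopes specialize to $H_0$-slopes.

Stable sheaves $F$ are locally free. Indeed,
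$$2\ge\chi(F^{\vee\vee},F^{\vee\vee})=2q\cdot\operatorname{length}(F^{\vee\vee}/F).$$

*The moduli space.* Stability is open on each of the two fibres, and is preserved by generization. So the stable bundles have a moduli algebraic space $\mathcal Y/O_K$. Each fibre is bounded by Langer's theorem [La], applied after tensoring with the dual of a fixed twisted bundle, as in [Li]. Hence $\mathcal Y$ has finite type.

The trace $\operatorname{Ext}^2(F,F)\to H^2(\mathcal O)$ is dual to the inclusion of scalars in $\operatorname{End}F$. It is therefore an isomorphism, even when $q=p$. It sends the obstruction to deforming $F$ to the obstruction for $\det F$, which vanishes. So $\mathcal Y$ is smooth.

For the valuative criteria, it suffices to use complete traits whose generic point lies in the dense generic fibre. Two stable limits of one bundle admit a nonzero map between them, so they are isomorphic. This gives separatedness.

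For existence of limits, apply Langton's algorithm [HL, Theorem 2.B.1], which uses the polarization only on the special fibre. If it did not stop, it would produce a formal flat quotient of smaller $H_0$-slope. Grothendieck's existence theorem algebraizes this quotient, contradicting $H$-stability. Thus $\mathcal Y$ is proper. ∎

**Corollary 4.2.** *If $H^2(X,\mathbf Z_{(p)})$ and $H^2(X',\mathbf Z_{(p)})$ are Hodge isometric and $X$ is good, then $X'$ is good.*

*Proof.* For $q\ne p$, the hypothesis of Proposition 4.1 holds by smooth proper base change. It remains to join two even unimodular lattices $\Lambda_1\ne\Lambda_2$ which agree at $p$ by such neighbours.

Following Kneser, choose $x\in\Lambda_2\setminus\Lambda_1$ with $qx\in\Lambda_1$ for a prime $q\ne p$. The neighbour of $\Lambda_1$ for $qx$ contains both $\Lambda_1\cap\Lambda_2$ and $x$. Induct on $[\Lambda_2:\Lambda_1\cap\Lambda_2]$. ∎

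For $q=p$ we need a criterion for extending $b$.

**Lemma 4.3.** *Let $\mathcal X$ be a smooth model, $T=H^2(X,\mathbf Z_p(1))$ and $M=M(T)$. Suppose that $b\in T/p\subset(M/p)[1/\mu]$ is part of a basis of $M/p$. Then $b$ extends to $H^2_{\rm fl}(\mathcal X,\mu_p)$, with nonzero restriction to $X_0$.*

*Proof.* Work over $O_{\bar K}$; a flat cohomology class descends to a finite extension. Flat cohomology of $\mu_p$ is syntomic cohomology in weight one, compatibly with the étale comparison [BMS2, §§7, 9, 10; BhL, §§7.5, 8.4]. Since $\mathcal X$ is proper, it is the cohomology of the fibre of
$$\varphi/\tilde\xi-1:\ \mathcal N^{\ge1}A\Omega/p\longrightarrow A\Omega/p .$$
Here $\tilde\xi=\varphi(\mu)/\mu$, and $\mathcal N^{\ge1}A\Omega$ is the fibre of $A\Omega\to\mathcal O$.

The hypothesis says that $y=\mu b$ is a basis vector of $H^2(A\Omega/p)$. It satisfies $\varphi(y)=\tilde\xi y$. Modulo $\tilde\xi$, Frobenius factors as
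$$H^2(A\Omega/p)\to H^2(\mathcal O/p)\to H^2(A\Omega/(p,\tilde\xi)).$$
By the Hodge–Tate filtration, the kernel of the second map is a quotient of $H^0(\Omega^1/p)$, which is zero for a K3 surface. So $y$ lifts to $H^2(\mathcal N^{\ge1}A\Omega/p)$.

Since $H^2(A\Omega/p)$ has no $\tilde\xi$-torsion, the lift is killed by $\varphi/\tilde\xi-1$. This gives the flat class. Its restriction to $X_0$ maps to the reduction of $y$ in $H^2(A\Omega/p)\otimes k$, which is nonzero. ∎

## 5. Supersingular points

In this section $k=\bar{\mathbf F}_p$.

**Lemma 5.1.** *Let $s\in S(k)$ be supersingular, and let $\Omega\subset N_s$ be a nonempty open set. Some $f\in N(s)\cap\Omega$ deforms to a characteristic zero lift $x\in S(O_K)$ of $s$.*

*Proof.* We first recall a bound of Ogus [Og], with a proof valid for all $p$. Let $D$ be an isoclinic crystal as in (I3), over any algebraically closed field, and put $N=D^{\varphi=1}$. Let $D^+\supsetneq D$ be the smallest $\varphi$-stable lattice containing $D$. Its dual is $N\otimes W$.

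By Nakayama, $D+pD^+\ne D^+$, so $D+pD^+$ does not contain $\varphi D$. The length one condition gives
$$\varphi D\cap(D+pD^+)=\varphi D\cap D.$$
Hence $D\cap pD^+$ is $\varphi$-stable. It contains $pD$, so $pD^+\subset D$, and therefore $pD^+\subset N\otimes W$. By duality, $D/(N\otimes W)$ has length at most $11$. Thus $N$ spans a subspace of dimension at least $10$ in $\operatorname{gr}^0(D/p)$.

Now let $\eta$ be a point of $S^\sharp_k$ with $N(\bar\eta)$ of rank $22$. Endomorphisms are defined over a separable extension of $k(\eta)$. So they deform along all tangent vectors given by derivations of $k(\eta)$. By (I4), $\operatorname{trdeg}_k k(\eta)\le10$.

Let $R$ be the completed local ring of $S_W$ at $s$. It is a domain of dimension $20$. Each component of $\operatorname{Spec}R/p$ dominates a $19$-dimensional subvariety of $S^\sharp_k$. So the elements of $N(s)$ which deform along that component span a proper subspace.

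Choose $f\in N(s)\cap\Omega$ outside these finitely many subspaces. Its deformation locus is a divisor in $\operatorname{Spec}R$ containing no component of the special fibre. It therefore has a characteristic zero point. ∎

**Proposition 5.2.** *Every supersingular point $s\in S(k)$ lies in $\rho(U)$.*

*Proof.* Put $N=N_s$. We induct on $[N^\vee:N]$, for all degrees $d$ simultaneously. By Proposition 3.1(5), it suffices to find one good lift of $s$.

**Case 1: $N$ is not maximal among lattices on which $Q$ is integral.** The set
$$\Omega=\{f\in N\setminus pN:\ f\cdot N\subset p\mathbf Z_p,\ Q(f)\in p^2\mathbf Z_p\}$$
is then nonempty and open. Choose $f$ and $x$ by Lemma 5.1. Put $X=X_x$, $T=H^2(X,\mathbf Z_p(1))$ and $M=M(T)$.

The vector $f\in T$ is Galois invariant, so it lies in $M$. It is nonzero in $D_s/p$, so there is $e\in M$ with $e\cdot f=1$. The plane $\langle e,f\rangle$ is self-dual, and we write $M=\langle e,f\rangle\perp M_0$.

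Let $X'$ be the $p$-neighbour of $X$ for $f$, with $p$-adic lattice $T'$. We claim that
$$M(T')=\langle pe,f/p\rangle\perp M_0. \tag{5.1}$$
The right side equals $\{z\in M:z\cdot f\in pA_{\inf}\}+A_{\inf}f/p$. So the two sides agree after inverting $\mu$, and also after inverting $p$. Both are free, and $A_{\inf}=A_{\inf}[1/p]\cap A_{\inf}[1/\mu]$. This proves (5.1).

Choose a primitive polarization and a marking of $X'$. Its $\ell$-adic cohomology is unramified, so its period has a reduction $s'$. This point is supersingular. By (5.1), $N_{s'}$ contains $N+\mathbf Z_pf/p$. By induction, $X'$ is good.

Choose $e_T\in T$ with $e_T\cdot f=1$. Then $X$ is the neighbour of $X'$ for $b=pe_T\in T'/p$. The difference $e_T-e\in M[1/\mu]$ is orthogonal to $f$, so it lies in $M(T')[1/\mu]$. Hence $b=pe$ in $(M(T')/p)[1/\mu]$. By (5.1) this is a basis vector. Lemma 4.3 and Proposition 4.1 show that $X$ is good.

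**Case 2: $N$ is maximal.** Let $\nu$ be the norm form of the unramified quadratic extension of $\mathbf Z_p$. The discriminant of $N\otimes\mathbf Q_p$ is unramified, since $D_s$ is self-dual. Also $N$ is not self-dual, since $\varphi D_s\ne D_s$. The classification of maximal lattices gives
$$N=N_0\perp N_1,\qquad N_1\cong p\nu,\qquad N_0\cong\mathbb H^{10}\ \text{ or }\ \mathbb H^9\perp\nu .$$

We first reduce to $p\nmid d$. Apply Lemma 5.1 to the set of $f$ with $Q(f)$ a unit. The resulting lift has a class in $\operatorname{Pic}\otimes\mathbf Z_p$ on which $Q$ is a unit. It therefore has a primitive ample class with this property. Use that class as polarization. This changes neither the crystal nor the question of whether the lift is good.

Now $Q(\lambda^\sharp)$ is a unit. Choose $f_1=\lambda^\sharp,f_2,\dots,f_{20}\in N(s)$ mapping to a basis of $N/(pN+N_1)$. Their Gram matrix is invertible modulo $p$, so they give a basis of $\operatorname{gr}^0(D_s/p)$. By (I4), their deformation equations are coordinates on the completion of $S^\sharp_W$.

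The completion of $S_W$ at $s$ maps finitely to the smooth divisor of $f_1$, and surjectively by dimension. So there is a lift $x\in S(O_K)$ on which all $f_i$ deform. The surface $X=X_x$ has Picard number $20$, and $\operatorname{Pic}(X)\otimes\mathbf Z_p\cong N_0$.

If $N_0\cong\mathbb H^{10}$, the $p$-adic transcendental lattice is $\mathbb H$. Its isotropic lines are then Galois stable with nonzero Hodge–Tate weights. They give nonzero slopes, which is impossible. So $N_0\cong\mathbb H^9\perp\nu$.

In every characteristic there is a K3 surface $Y_0$ of Artin invariant one. It has
$$\mathrm{NS}(Y_0)\cong\mathbb H\perp E_8(-1)^2\perp\mathfrak O(-1),$$
where $\mathfrak O$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$, with its norm form [RS, DK]. At $p$ this lattice is $N_0\perp p\nu$. At every other prime it is $\mathbb H^{11}$.

By Hasse–Minkowski and weak approximation, $\operatorname{Pic}(X)\otimes\mathbf Z_{(p)}$ embeds in $\mathrm{NS}(Y_0)\otimes\mathbf Z_{(p)}$. Using the Weyl group, we may assume that the image contains a nef and big class. The image is self-dual, so its Chern classes are independent in $H^1(Y_0,\Omega^1)$. Hence $Y_0$ lifts over $W$ together with these line bundles. The generic fibre $Y$ is good, and has the same Picard lattice as $X$ over $\mathbf Z_{(p)}$.

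Witt's theorem over local rings extends this isometry to $H^2(-,\mathbf Z_{(p)})$. The transcendental lattices have rank two. After composing with a reflection in a transcendental vector of unit norm if necessary, we obtain a Hodge isometry. By Corollary 4.2, $X$ is good. ∎

## 6. Kulikov surfaces in families

### 6.1 The complex theory

We use the following facts from [Ku, PP, SB, Fr, FS], collected in [AE, §§3–4].

After base change, a degeneration of complex quasi-polarized K3 surfaces with infinite monodromy has a Kulikov model on which $L$ is nef. A further base change makes the dual complex simplicial. The special fibre $Y=\bigcup V_i$ has one of two forms.

- *Type III.* The dual complex is a sphere. Each $V_i$ is rational, and its double curves form an anticanonical cycle. We put $E=\mathbf G_m$.
- *Type II.* The components form a chain. The two ends are rational and the others are elliptic ruled. The double curves are copies of an elliptic curve $E$, and form an anticanonical divisor on each component.

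Let $\tilde J\subset\bigoplus\mathrm{NS}(V_i)$ consist of the tuples whose degrees agree on each double curve. Let $\xi_i\in\tilde J$ be the class of $\mathcal O(V_i)$, and let $\Xi$ be the span of these classes. Their only relation is $\sum\xi_i=0$. The group $J=\tilde J/\Xi$ is **torsion-free**, of rank $19$ in type III and $18$ in type II.

The obstruction to gluing line bundles is a homomorphism $\psi:\tilde J\to E$, and $\operatorname{Pic}Y=\ker\psi$. We write $E$ additively. The sheaf $T^1=\mathcal Ext^1(\Omega_Y,\mathcal O_Y)$ is trivial on the singular locus exactly when $\psi(\Xi)=0$. This holds for the special fibre of a Kulikov model. The induced map $J\to E$ is the extension class of the monodromy invariant part of the limit mixed Hodge structure.

### 6.2 Families over $W$

Let $\mathbf E$ be $\mathbf G_{m,W}$ in type III. In type II, let it be the universal elliptic curve over a fine modular curve over $W$ of level prime to $p$. The gluing obstruction $\psi$ makes sense over any base.

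**Lemma 6.1.** *There is a smooth $W$-scheme $\mathbf T$, carrying a locally trivial family of normal crossings surfaces of the combinatorial type of $Y$, with the following properties.*

1. *The map $\psi:\mathbf T\to\operatorname{Hom}(\tilde J,\mathbf E)$ is smooth.*
2. *Every locally trivial deformation of a geometric fibre over a complete local ring is induced from $\mathbf T$.*
3. *Suppose that $\psi_Y$ takes values in $O_K^\times$ (type III), or that $E$ has good reduction (type II). Then $Y$ is the generic fibre at a point of $\mathbf T(O_K)$.*

*Proof.* *Type III.* After blowing up nodes of its cycle, each $V_i$ is obtained from a toric surface by successively blowing up smooth points of the boundary [AE, §3.1]. Let $\mathbf T$ be the torus with one coordinate for each of these smooth points, and one for the gluing of each double curve. Perform the blow-ups, the contractions back to the nodes, and the gluings over $\mathbf T$.

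For $\gamma\in\tilde J$, the function $\psi(\gamma)$ is a monomial up to sign. Its exponents are, up to signs, the degrees of $\gamma$ on the exceptional classes and on the double curves. These classes, together with the curves contracted to nodes, generate the unimodular Picard lattices of the blown-up components. So $\tilde J\to X^*(\mathbf T)$ is injective modulo every prime. Hence $\psi$ is a translate of a split surjection of tori, which proves (1).

The tori of the toric surfaces act on $\mathbf T$ without changing the surface. A character of $\mathbf T$ is invariant exactly when its exponents satisfy the balancing condition on each toric surface. This is the condition for them to be the degrees of a line bundle. So the fibres of $\psi$ are orbits, and (3) follows.

*Type II.* Identify the double curves using the rulings, and choose an origin. Each component is obtained by successive blow-ups at points of the double curves, starting from one of the following surfaces:

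- the plane containing $E$, embedded by $\mathcal O(2[0]+[a])$;
- the surface $\mathbf P(\pi_*\mathcal O([0]+[a']))$, where $\pi:E\to\mathbf P^1$ is given by $\mathcal O([0]+[a])$; this is $\mathbf F_0$ or $\mathbf F_2$;
- the surface $\mathbf P_E(\mathcal O\oplus\mathcal O(n[0]+[a]))$ with its two disjoint sections.

Let $\mathbf T=\mathbf E^r$ parametrize the points $a,a'$ and the centres of the blow-ups. Then (3) follows from properness of $E$.

The map $\psi$ comes from a homomorphism $\tilde J\to\mathbf Z^r$. This records all coordinates of $\gamma$ in the evident bases, except the coefficient of the fibre class on each middle component. That coefficient is determined by matching degrees with the preceding component. So the homomorphism is injective modulo $p$, which proves (1).

In both types, (2) holds because $(-1)$-curves, their contractions, and rulings extend to deformations, while toric pairs and the plane are rigid. ∎

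Since $J$ is torsion-free, the locus $\psi(\Xi)=0$ in $\mathbf T$ is smooth over
$$\mathbf H=\operatorname{Hom}(J,\mathbf E).$$
In both types, $\mathbf H$ is smooth over $W$ of relative dimension $19$.

On this locus $T^1$ is trivial, locally on the base. This holds in characteristic zero, and extends because $\operatorname{Pic}^0$ of the singular curve is separated. Let $\mathbf T^\dagger$ be the space of trivializations of $T^1$. It is a torsor under one copy of $\mathbf G_m$ for each connected component of the singular curve.

Such trivializations correspond to log structures of semistable type [Ol]. So $\mathbf T^\dagger$ carries a log smooth family. Its logarithmic Kodaira–Spencer map is surjective at every point, by Lemma 6.1(2).

**Lemma 6.2.** *Every geometric fibre $Y_0$ over $\mathbf T^\dagger$ satisfies $\omega\cong\mathcal O$, $H^1(\mathcal O)=0$, $h^2(\mathcal O)=1$ and $H^2(T_{\log})=0$.*

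*Proof.* The class of $\omega$ in $\tilde J$ is zero, so $\omega$ is trivial. The Mayer–Vietoris sequence gives the cohomology of $\mathcal O$. By duality, it remains to show that a global logarithmic $1$-form vanishes.

Its residues along the double curves form a $1$-cocycle on the dual complex. So they are of the form $a_j-a_i$. The residue exact sequence on each component gives $\sum a_i\xi_i=0$ in $\tilde J$ tensored with the ground field. Since $J$ is torsion-free, all $a_i$ are equal.

The form is thus regular on each component. It vanishes on the rational components. In type II it then vanishes along the whole chain, by restriction to the double curves. ∎

Let $R_0$ be the completed local ring of $\mathbf T^\dagger$ at a $k$-point. By Lemma 6.2 and log deformation theory [Ka, 3.14], the family extends to a proper $t$-adic formal scheme
$$\mathfrak X\longrightarrow\operatorname{Spf}R_0[[t]]$$
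with local equations $x_1\cdots x_j=t$. Surjectivity of the Kodaira–Spencer map gives the following versality property.

> (V) Let $r:R_0\to O_K\subset\mathbf C$ be a point. Every log smooth deformation over $\mathbf C[[t]]$ of the complex log surface at $r$ is induced by a $W[[t]]$-homomorphism $R_0[[t]]\to\mathbf C[[t]]$ lifting $r$.

### 6.3 Algebraization

We do not need to algebraize the whole formal family. The following suffices.

**Lemma 6.3.** *Let $R$ be a regular quotient of $R_0[[t]]$ in which $pt\ne0$. Let $L$ be a line bundle on $\mathfrak X_R$ which is nef of square $2d$ on the closed fibre.*

1. *Let $R\to O$ be a map to a complete discrete valuation ring, sending $t$ to a nonzero nonunit. Then $\mathfrak X_O$ algebraizes. Its generic fibre is a K3 surface on which $L$ is nef, and this surface has a Kulikov model over $O$.*
2. *Put $\mathcal R=\bigoplus_{n\ge0} H^0(\mathfrak X_R,L^n)[1/t]$. Over the completion of $R[1/t]$ at any maximal ideal, $\mathcal R$ is the section ring of a smooth quasi-polarized K3 family. At the points in (1), its fibres are the section rings of the surfaces in (1).*

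*Proof.* (1) The rigid generic fibre is smooth and proper, with $\omega\cong\mathcal O$, $H^1(\mathcal O)=0$ and $\chi(L^n)=dn^2+2$. By duality, $h^0(L^n)+h^0(L^{-n})$ grows quadratically.

If the field of meromorphic functions had transcendence degree at most one, these spaces would embed in linear systems of degree $O(n)$ on a curve. So the algebraic dimension is two, and the surface is projective [Ue, §5; Mi, §4.1].

By Raynaud's theorem on formal models, a blow-up of a projective model dominates $\mathfrak X_O$. Artin's contraction theorem [Ar, Theorem 3.1] then algebraizes $\mathfrak X_O$. Nefness passes from the special fibre to the generic fibre.

The local equations are $x_1\cdots x_j=\text{unit}\cdot\pi^e$ with $j\le3$. The standard $e$-fold subdivision of the dual complex gives a crepant toroidal resolution with reduced special fibre. This is a Kulikov model.

(2) The complexes $R\Gamma(\mathfrak X_R,L^n)$ are perfect and commute with base change. A maximal ideal $y$ of $R[1/t]$ comes from a one-dimensional quotient of $R$, so (1) applies at $y$. A nef and big line bundle on a K3 surface has no higher cohomology. Hence the graded pieces of $\mathcal R$ are locally free and commute with base change.

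Over $R[1/t]/y^n$, the generic fibre of the formal family is a smooth analytic thickening of the projective surface at $y$. Algebraic and analytic thickenings, and their line bundles, are governed by the same coherent cohomology groups, by GAGA. So these thickenings are algebraic. The resulting formal point of the algebraic stack $\mathcal M$ is effective, and has the stated section ring. ∎

## 7. Covering the boundary

### 7.1 Toroidal compactifications

Let $x\in S(K)$ be a point which does not extend to $O_K$. The monodromy pairing of $A_x$ spans a ray $\tau$ of positive semidefinite forms. Choose a smooth projective admissible cone decomposition containing $\tau$. Let $\bar{\mathcal A}$ be the associated compactification, and let $\bar S$ be its normalization in $\mathrm{Sh}$.

**(I6)** [FC, Chapters IV–V]. The boundary of $\bar{\mathcal A}$ has normal crossings. Locally, the $\ell$-power torsion of $A$ generates all $\ell$-power roots of the equations of its branches. Some divisor $\Delta$ supported on the boundary is ample relative to the minimal compactification.

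The point $x$ specializes into the stratum $Z_\tau$. This stratum carries the abelian part $B$ of the degeneration, and sections $c(\chi)$ of $B$ describing the extension by the torus. The map to the minimal compactification remembers $B$, up to finite level data. If $B=0$, then $Z_\tau$ is a union of split tori. These descriptions agree with the complex analytic ones [MP2].

**(I7)** [MP2, Theorem 4.1.5]. The preimage $\partial_\tau\subset\bar S$ of $Z_\tau$ is a union of strata which are flat over $\mathbf Z_{(p)}$. This holds for arbitrary level at $p$.

By an *arc* we mean a Kulikov model over $\mathbf C[[t]]$ with nef $L$, together with a marking of its geometric generic fibre. Its *centre* is the limit of its period in $\bar S(\mathbf C)$. Every complex boundary point is the centre of an arc: choose an algebraic curve through it which meets $\mathrm{Sh}$, and apply §6.1.

**Lemma 7.1.** *Consider an arc with special fibre $Y$ and centre $z\in\partial_\tau(\mathbf C)$. Let $\gamma\in J$.*

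1. *In type III, $B=0$, and a positive power of $\psi(\gamma)$ is the value at $z$ of a character of the torus $Z_\tau$.*
2. *In type II, $B$ is nonzero and is prime-to-$p$ isogenous to a power of an elliptic curve isogenous to $E$. A positive multiple of $\psi(\gamma)$ is a sum of points $h(c(\chi))$ with $h\in\operatorname{Hom}(B,E)$.*

*Proof.* By Artin approximation we may assume that the arc converges. Let $H=H_1(A)$. Clifford multiplication embeds the limit mixed Hodge structure $V$ in $\operatorname{End}H$.

Up to a scalar, the logarithm of monodromy is the Clifford product $\mathsf N=\delta\epsilon$. Here $\delta$ is isotropic and $\epsilon\perp\delta$. Moreover $\epsilon^2\ne0$ exactly in type III [AE, §3.3]. Since $\psi(L)=0$, we may work rationally and assume $\gamma\perp L$.

In type III, the image of $\mathsf N$ has half the dimension of $H$, so $B=0$. Let
$$u\in\operatorname{Hom}(\operatorname{gr}_0H,\operatorname{gr}_{-2}H)\otimes\mathbf C^\times$$
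be the extension class of $H$. The characters of $Z_\tau$ are the linear forms in $u$ which vanish on $\mathsf N$. The extension class of $\gamma\in\operatorname{gr}_0\operatorname{End}H$ is the commutator $[\gamma,u]$. Projecting onto $W_{-2}V$ expresses $\psi(\gamma)$ as a rational linear form in $u$. This form vanishes on $\mathsf N$, because $[\gamma,\mathsf N]=0$.

In type II, use $\mathbf Z_{(p)}$-coefficients. Then $H$ is free of rank one over the Clifford algebra. Let $I$ be the saturated isotropic plane containing $\delta$ and $\epsilon$. Rationally, $I$ is $H_1(E)$. We have $W_{-1}H=IH$ and $W_{-2}H=I^2H$. Multiplication gives an isomorphism of Hodge structures
$$I\otimes\operatorname{gr}_0H\cong\operatorname{gr}_{-1}H=H_1(B).$$
This proves the first assertion.

Finally, $\operatorname{gr}_{-1}\operatorname{End}H$ is a sum of copies of $H_1(B)$. The extension class of $\gamma$ in its Jacobian is the commutator of $\gamma$ with the extension classes between adjacent weights of $H$. Those classes are given by the points $c(\chi)$. Projecting rationally onto $I$ proves the second assertion. ∎

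All the moduli spaces involved are defined over $\mathbf Q$. So the lemma holds over any algebraically closed field abstractly isomorphic to $\mathbf C$.

### 7.2 The covering theorem

**Theorem 7.2.** *Let $K$ have characteristic $0$ or $p$. Suppose that $x\in S(K)$ does not extend to $O_K$. Then $x$ lifts to a point of $U(K)$ whose K3 surface has a Kulikov model.*

*Proof.* We work over $W$. Let $s\in\partial_\tau(k)$ be the specialization of $x$. We construct a formal family whose periods cover the completed local ring of $\bar S$ at $s$.

**Step 1: a Kulikov surface over a $p$-adic ring.** By (I7), lift $s$ to $z\in\partial_\tau(O_F)$, with $F$ finite over $W[1/p]$. Choose an arc with centre $z$, as constructed above. Let $(Y,L)$ be its special fibre.

By Lemma 7.1, $\psi_Y$ takes unit values in type III, and $E$ has good reduction in type II. By Lemma 6.1(3), $Y$ extends over $O_F$, after enlarging $F$. Apply Lemma 2.1 to each component to make $L$ nef on the closed fibre $Y_0$. By Lemma 6.1(2), the new family still comes from $\mathbf T(O_F)$. The equations $\psi(\Xi)=\psi(L)=0$ hold on it, since they hold generically.

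The arc trivializes $T^1$ on $Y$. We may rescale this trivialization freely. In type III, rescale $t$. In type II, also use the $\mathbf G_m$-actions along the rulings of the middle components. These fix the double curves and scale their two normal bundles inversely.

We thus obtain a point $r\in\mathbf T^\dagger(O_F)$. Form $R_0$ and $\mathfrak X$ at its reduction. By (V), the arc is induced from $\mathfrak X$.

**Step 2: a regular base on which $L$ extends.** Since $H^1(Y_0,\mathcal O)=0$, the relative Picard space is unramified modulo each power of $t$. Its local scheme at a line bundle on $Y_0$ is the closed locus where that bundle extends. Since $h^2(\mathcal O)=1$, this locus is cut out in $R_0[[t]]$ by one equation, as in [De1]. Let $g_L$ be the equation for $L$. Modulo $t$, it defines $\psi(L)=0$.

Write $L=p^n\gamma$ in $J$, with $\gamma\notin pJ$. The map $\psi(\gamma):\mathbf T^\dagger\to\mathbf E$ is smooth. If $n=0$, put $h=g_L$.

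If $n>0$, lift $p^{n-1}\gamma$ to $L'\in\tilde J$. Let $g_{L'}$ be its equation, with $g_{L'}=1$ if $L'$ is not a line bundle on $Y_0$. The bundles $\mathcal O(V_i)$ exist on all of $\mathfrak X$. So $L$ extends wherever $L'$ does, and $g_{L'}$ divides $g_L$. Put $h=g_L/g_{L'}$.

Modulo $t$, the element $h$ defines the inverse image under $\psi(\gamma)$ of the divisor
$$\mathbf E[p^n]-\mathbf E[p^{n-1}],$$
or of the zero section if $n=0$. This divisor is regular and flat over $W$. For $\mathbf G_m$ it is $\operatorname{Spec}W[\zeta_{p^n}]$. For the universal elliptic curve it is the moduli scheme of $\Gamma_1(p^n)$-structures [KM, Theorem 5.1.1].

The arc satisfies $g_L=0$. If $n>0$, then $\psi_Y(L')\ne0$, since otherwise $L$ would be divisible by $p$ in the cohomology of the nearby fibre. So the arc factors through
$$R=R_0[[t]]/(h).$$
The ring $R/t$ is regular and flat over $W$, of dimension $\dim R_0-1$. Hence $R$ is regular, $t$ is a regular parameter, and $\dim R=\dim R_0$.

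**Step 3: periods away from $t=0$.** Apply Lemma 6.3. The graded ring $\mathcal R$ defines a quasi-polarized K3 surface over $\operatorname{Frac}R$. Its polarization is primitive, since it is primitive on the arc. Let $R'$ be the normalization of $R$ in a finite extension over which all its markings are defined. This is a complete local domain. Lift the arc to $R'$, after adjoining a root of its parameter.

Let $T$ be the strictly henselized completion of $\operatorname{Spec}R'[1/t]$ at a closed point. Over $T$ there is a smooth family, by Lemma 6.3(2). This family lifts to $U_0$. Since $T$ is normal, each generic marking lifts it further to $U$. By faithfully flat descent, each marking defines a morphism
$$\operatorname{Spec}R'[1/t]\to S .$$
Markings form a finite étale cover in characteristic zero. So we can choose the marking which specializes to the given one on the arc.

Lemma 6.3(2) also shows that $V_\ell$ is a local system on $\operatorname{Spec}R[1/t]$. The divisor $t=0$ is regular, with generic point of characteristic zero. By Abhyankar's lemma [SGA1, XIII.5],

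> (†) $V_\ell$ becomes trivial after adjoining all prime-to-$p$ roots of $t$.

**Step 4: the period map extends to $\operatorname{Spec}R'\to\bar S$.** Let $\Gamma$ be the normalized closure of its graph. It is proper and birational over $\operatorname{Spec}R'$. Its closed fibre is connected, and hence so is the divisor $\Gamma_0=\{t=0\}$.

Let $y\in\Gamma_0$. Let $q$ be a local equation of a boundary branch of $\bar{\mathcal A}$ through the image of $y$. Pull $q$ back to the strict henselization of $\Gamma$ at $y$. There it is a unit away from $t=0$.

By (†), (∗) and (I6), and because $\ell$ is odd, $q$ acquires all $\ell$-power roots after adjoining roots of $t$. By Kummer theory, for every $j$ it is a power of $t$ times an $\ell^j$-th power. So for any two prime divisors of $\Gamma_0$ through $y$, with valuations $v$ and $v'$,
$$v(q)v'(t)\equiv v'(q)v(t)\pmod{\ell^j}\qquad\text{for all }j.$$
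Thus $\operatorname{div}q$ is locally a positive rational multiple of $\operatorname{div}t$.

By connectedness, $\Gamma_0$ maps into a single stratum, and the pullback of $\Delta$ is a rational multiple of $\operatorname{div}t$. The arc shows that the stratum is $Z_\tau$. Specializing its centre shows that some point of the closed fibre maps to $s$.

Suppose that the closed fibre contains a curve $C$. Then $\Delta\cdot C=0$. We claim that the abelian part $B$ is constant on $C$. In type III it is zero.

In type II, (I7) shows that the generic point of $C$ maps to a specialization of a characteristic zero point of $\partial_\tau$. By Lemma 7.1(2), after a finite cover of $C$, the abelian scheme $B$ is prime-to-$p$ isogenous to a power of an elliptic curve. An elliptic curve over a complete curve is isotrivial. So $B[p^\infty]$ is pointwise constant, and $B$ is constant by (I5).

Thus $C$ is contracted in the minimal compactification. It is not contracted in $\bar{\mathcal A}$, so relative ampleness gives $\Delta\cdot C>0$. This is a contradiction. Hence $\Gamma=\operatorname{Spec}R'$, and its closed point maps to $s$.

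**Step 5: surjectivity.** Let $\Phi$ be an irreducible component of the fibre of $\operatorname{Spec}R'\to\bar S$ over $s$. It lies in a component $\Gamma_1$ of $\{t=0\}$. We claim that $\Phi\to\mathbf H$ is constant.

The generic point of $\Gamma_1$ has characteristic zero. Complete $R$ along $t=0$ at that point. Lemma 6.3(1) gives an arc over the algebraically closed residue field, to which Lemma 7.1 applies. The resulting homomorphisms and identities extend over a finite normal cover of $\Gamma_1$. We restrict them to $\Phi$.

In type III, a power of each $\psi(\gamma)$ is then constant on $\Phi$, so $\psi$ is constant. In type II, $B$ and the points $c(\chi)$ are constant on $\Phi$. The curve $E$ is an isogeny factor of a constant abelian variety, so it is isotrivial. Homomorphisms between constant abelian varieties are constant. Hence a multiple of each $\psi(\gamma)$ is constant. This proves the claim.

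The map $\mathbf T^\dagger\to\mathbf H$ is smooth, and $\mathbf H$ has total dimension $20$. Therefore
$$\dim\Phi\le\dim R_0-20=\dim R'-20.$$
Lift a system of parameters of the fibre over $s$ to $R'$, and let $R''$ be the quotient by these elements. It has dimension at least $20$, and is finite over $\widehat{\mathcal O}_{\bar S,s}$. The latter ring is a domain of dimension $20$. Hence
$$\operatorname{Spec}R''\to\operatorname{Spec}\widehat{\mathcal O}_{\bar S,s}$$
is finite and surjective.

So $x$ lifts to a local homomorphism $R'\to O_K$. The image of $t$ is nonzero, because $x$ does not lie in the boundary. Lemma 6.3(1) gives a Kulikov model. By Step 3, its generic fibre is carried by a point of $U$ above $x$. ∎

## 8. Proof of the main theorems

**Theorem 8.1.** *For every $p$ and $d$, the map $\rho:U\to S$ is surjective.*

*Proof.* It is surjective in characteristic zero by (I1). Take $k=\bar{\mathbf F}_p$, and suppose that the closed set $Z=S_k\setminus\rho(U_k)$ is nonempty.

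*The set $Z$ is proper.* Otherwise some $k((u))$-point of $Z$ does not extend to $S(k[[u]])$. By Theorem 7.2 it lifts to $U$, a contradiction.

*The set $Z$ is stable under Hecke correspondences at $\ell$.* These correspondences are finite étale over $S$. So two related points lift to related points in characteristic zero. The two K3 surfaces have Hodge isometric cohomology over $\mathbf Z_{(p)}$. Apply Corollary 4.2 and Proposition 3.1(5).

Choose an Ekedahl–Oort stratum which is minimal among those meeting the image of $Z$. Its preimage in $Z$ is proper and quasi-affine, hence finite. It is also Hecke stable. So some $s\in Z(k)$ has a finite $\ell$-adic Hecke orbit.

We show that $s$ is supersingular, by an argument of Chai [Ch]. Put $G=\mathrm{GSpin}(V)$. Since the orbit is finite, the elements of $G(\mathbf Q_\ell)$ induced by self-quasi-isogenies of $A_s$ form a cocompact subgroup. They commute with the Frobenius element $\pi\in G(\mathbf Q_\ell)$ over a large finite field. So the conjugacy class of $\pi$ is bounded.

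An element with bounded conjugacy class commutes with every split one-parameter subgroup. Hence $\pi$ preserves every isotropic line in the isotropic space $V_\ell$, and is central. It therefore acts as a scalar on $T_\ell A_s$, and $s$ is supersingular. This contradicts Proposition 5.2. ∎

**Proof of Theorem A.** Choose a primitive ample class on $X$, of square $2d$. The pair defines a point of $U(K)$. When $\operatorname{char}K=p$, this uses that the pair lifts to characteristic zero [De1]. Let $x\in S(K)$ be its period.

If $x$ extends to $O_K$, then Theorem 8.1 and Proposition 3.1(3) give a smooth family over $O_K$ with period $x$. If it does not, Theorem 7.2 gives a Kulikov model with period $x$. In both cases, Proposition 3.1(4) identifies the generic fibre with $X$ after a finite extension. ∎

**Proof of Theorem B.** Necessity is smooth proper base change. Conversely, suppose that inertia acts through a finite quotient. The statement (∗) holds for every prime different from $p$, so $A_x$ has potentially good reduction. Hence $x$ extends to $O_K$, and the first case above gives a smooth model. ∎
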